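# Policy effect evaluation with more covariates than units and an unknown covariate covariance

Claude

*Autonomous unpublished manuscript*

## Abstract

Covariate-adjusted estimators of a policy effect learn an outcome trend in a comparison group and carry it over to the treated units. When the number of covariates $p$ is proportional to the sample size $n$ and nothing is sparse, root-$n$ estimation is known to be possible if $p<n$ or if the covariate covariance is known. We settle the remaining case, for covariates that are Gaussian within groups. Suppose that $p/n\to\gamma>1$ and that the covariance is unknown, with eigenvalues in $[1/\kappa,1]$. We show that the minimax root mean squared error for the average effect on the treated is $n^{-\omega/2+o(1)}$, where $\omega=\omega(\gamma,\kappa)\in(0,1)$ is an explicit ratio of elliptic integrals. A polynomial rate is therefore always attainable, and the root-$n$ rate never is. Our estimator extrapolates a penalized bias term to zero penalty. The matching lower bound uses a conjugate prior whose marginal likelihood can be computed exactly. The same exponent governs offset effects under spillover and the explained variance in linear regression.

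## 1 Introduction

Treated and comparison units in a policy study often differ in many ways at once. Stores on two sides of a tax border differ in the baseline prices of hundreds of products, and hospitals in two states differ in their mix of thousands of diagnoses. Each difference may matter little, while together they bias a difference-in-differences (DiD) comparison. In such studies the covariates can outnumber the units, and there is little reason to expect sparsity.

Our setting is adapted from Lee, Hettinger and Mitra (2023). They express an effect that is never observed on the treated as an estimable contrast minus an *offset*. They recover the offset by fitting conditional means in other groups and averaging them over the covariates of the treated, with a doubly robust correction as in Sant'Anna and Zhao (2020). Their theory has a fixed number of covariates.

We ask how accurately an analogous offset, and hence a policy effect, can be recovered when $p>n$ and the covariate covariance $\Sigma$ must be learned from the same data. Neither the outcome regression nor the propensity score can then be estimated consistently.

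Most high-dimensional methods avoid this question by assuming sparsity (Belloni, Chernozhukov and Hansen, 2014; Athey, Imbens and Wager, 2018). Without sparsity, Yadlowsky (2022) and Jiang et al. (2022) analyzed regression and doubly robust estimators when $p$ is a fraction of $n$. Celentano and Wainwright (2023) obtained consistency for $p>n$ with known $\Sigma$. Chen, Liu and Mukherjee (2024) obtained root-$n$ estimators when $\Sigma$ is known or the sample covariance is invertible.

The same obstacle arises for the explained variance in linear regression (Dicker, 2014), where the closest results are found. Verzelen and Gassiat (2018) showed that consistency can fail for unknown $\Sigma$ when $p\ge n^{1+c}$. Kong and Valiant (2018) gave consistent estimators based on polynomial approximation of $\Sigma^{-1}$, together with lower bounds for fixed accuracy. Their error bound at degree $k$ carries a factor $k^{O(k)}$, and for $p\asymp n$ it yields the rate $n^{-c/\log\log n}$. For $p/n\to\gamma>1$, we know of no earlier polynomial upper bound, and of no lower bound that excludes the root-$n$ rate. In nonparametric regression, an unknown design is also known to affect minimax exponents (Aronow and Lopatto, 2026).

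In this work, we determine the exact exponent for every $\gamma$ and $\kappa$. The doubly robust correction can be viewed as a linear extrapolation in a penalty parameter. Extrapolating in this parameter as far as the data permit gives an optimal estimator.

Section 2 states the model and the estimand. Section 3 presents the estimator, the lower bound and two extensions. Section 4 illustrates the exponent, and Section 5 discusses limitations. The proofs are in the Supplementary Materials.

## 2 Setting and Target Estimands

We observe i.i.d. triples $(A_i,X_i,Y_i)$, $i=1,\dots,n$. Here $A_i\in\{0,1\}$ indicates the treated group, $X_i\in\mathbb R^p$ contains baseline covariates, and $Y_i$ is the change in the outcome between the pre- and post-treatment periods. Let $Y^{(1)}$ and $Y^{(0)}$ be the potential changes with and without the policy. Everything below also applies to a cross-sectional outcome under unconfoundedness. Fix constants $\kappa>1$, $B\ge2$ and $0<\pi_0\le1/4$.

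**Assumption 2.1** (Consistency and conditional parallel trends). $Y=Y^{(A)}$, and $E(Y^{(0)}\mid A=a,X)=\beta_0+X^\top\beta$ for $a=0,1$.

**Assumption 2.2** (Gaussian covariates). $X\mid A=a\sim N(\mu_a,\Sigma)$, with $\kappa^{-1}I\preceq\Sigma\preceq I$.

**Assumption 2.3** (Overlap and moments). For $a=0,1$, we have $Pr(A=a)\ge\pi_0$ and $E(Y^4\mid A=a)\le B^2$. Moreover, $(\mu_1-\mu_0)^\top\Sigma^{-1}(\mu_1-\mu_0)\le B$.

All of $\mu_0,\mu_1,\Sigma,\beta_0,\beta$ are unknown. Under Assumption 2.2 the propensity score is exactly logistic, with slope $\alpha=\Sigma^{-1}(\mu_1-\mu_0)$. Thus both of the usual working models are correct, and the only difficulty is the dimension.

### 2.1 Target estimand

Put $u=\mu_1-\mu_0$ and $v=\mathrm{Cov}(X,Y\mid A=0)=\Sigma\beta$. The average treatment effect on the treated is

$$
\tau:=E(Y^{(1)}-Y^{(0)}\mid A=1)=\underbrace{E(Y\mid A=1)-E(Y\mid A=0)}_{\text{unadjusted DiD}}-\underbrace{u^\top\Sigma^{-1}v}_{\text{offset }\theta}. \tag{1}
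$$

The offset is the change in the control regression when it is averaged over the treated instead of the controls. We study the minimax error

$$
\mathcal R_n=\inf_{\hat\tau}\ \sup_P\ \{E_P(\hat\tau-\tau)^2\}^{1/2},
$$

where $P$ ranges over the laws satisfying Assumptions 2.1–2.3.

### 2.2 Penalized offsets

Let $(\lambda_j,q_j)$ be the eigenpairs of $\Sigma$, and let $\nu$ be the signed measure with mass $(u^\top q_j)(v^\top q_j)$ at $\lambda_j$. It is supported on $[1/\kappa,1]$ and has total variation at most $|u||v|\le B$. Define

$$
g(w)=u^\top(\Sigma-wI)^{-1}v=\int\frac{d\nu(\lambda)}{\lambda-w},\qquad\text{so that }\theta=g(0).
$$

For $w<0$, let $\beta_w=(\Sigma-wI)^{-1}v$ and $\alpha_w=(\Sigma-wI)^{-1}u$ be the ridge versions of the two nuisance parameters. The regression form $u^\top\beta_w$ and the weighting form $\alpha_w^\top v$ of the offset both equal $g(w)$. Their doubly robust combination is

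$$
u^\top\beta_w+\alpha_w^\top v-\alpha_w^\top\Sigma\beta_w=g(w)-wg'(w). \tag{2}
$$

This is the tangent line to $g$ at $w$, evaluated at zero. Bruns-Smith et al. (2023) give related identities. The error of (2) is $(\alpha-\alpha_w)^\top\Sigma(\beta-\beta_w)$, which is again an offset and can be corrected in turn.

We will see that $g(w)$ can be estimated at the root-$n$ rate for non-real $w$ outside the disc $|w-1|\le\sqrt\gamma$. When $\gamma>1$, the origin lies inside this disc. The rate for $\theta$ is then the cost of extrapolating from the boundary of the disc to the origin.

To state this cost, let $\gamma>1$ and put

$$
e_\pm=(\sqrt\gamma\pm1)^2,\qquad \ell=\ell(\gamma,\kappa)=\frac{\gamma}{\kappa-1}-\frac1\kappa>0,
$$

$$
\omega(\gamma,\kappa)=\frac{\displaystyle\int_{-\ell}^{0}\{(x+\ell)(e_--x)(e_+-x)\}^{-1/2}\,dx}{\displaystyle\int_{-\ell}^{e_-}\{(x+\ell)(e_--x)(e_+-x)\}^{-1/2}\,dx}. \tag{3}
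$$

The substitution $x=-\ell+(e_-+\ell)\sin^2\phi$ shows that $\omega$ is continuous, lies in $(0,1)$, and tends to $1$ as $\gamma\downarrow1$. We set $\omega=1$ for $\gamma\le1$.

## 3 Estimators

Throughout, $p/n\to\gamma\in(0,\infty)$. The constants $c,C>0$ do not depend on $n$ or on $P$, and may change from line to line. We write $\mathbb C_+$ for the open upper half-plane.

### 3.1 An extrapolated offset estimator

Fix $0<\varepsilon<\pi_0/8$ and put $k=\lfloor\varepsilon n\rfloor$. If either group has fewer than $\pi_0n/2$ units, report zero. Otherwise, compute three statistics from disjoint sets of units.

1. Let $\hat u$ be the difference between the covariate means of $k$ treated units and $k$ controls.
2. Let $\hat v$ be the average of $(X-X')(Y-Y')/2$ over $k$ pairs of controls.
3. Let $S$ be the pooled within-group sample covariance of the remaining covariate vectors. It has $N=n-4k-2$ degrees of freedom.

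For $z\in\mathbb C_+$, define

$$
G(z)=(S-zI)^{-1},\qquad \hat m(z)=\frac1N\operatorname{tr}G(z)+\frac{p-N}{Nz},\qquad \bar m(z)=E\hat m(z).
$$

Let $\gamma_N=p/N$, let $H$ be the empirical distribution of the eigenvalues of $\Sigma$, and put

$$
Z(w)=w+\gamma_N\int\frac{\lambda w}{w-\lambda}\,dH(\lambda).
$$

The following lemma is a form of the anisotropic Marchenko–Pastur law (Hachem et al., 2013; Knowles and Yin, 2017). We include a short proof for the Gaussian case.

**Lemma 3.1.** *Let $\mathcal K\subset\mathbb C_+$ be compact. Uniformly over $z\in\mathcal K$ and real unit vectors $a,b$:*

*(i) $\operatorname{Im}\bar m\ge c$ and $E|\hat m-\bar m|^2\le C/N$;*

*(ii) $E\,|a^\top Gb+z^{-1}a^\top(I+\bar m\Sigma)^{-1}b|^2\le C/N$;*

*(iii) $|Z(-1/\bar m)-z|\le CN^{-1/2}$.*

By part (ii), $\hat u^\top G(z)\hat v$ estimates a multiple of the penalized offset $g(-1/\bar m(z))$. We fit all of these offsets at once. Among real signed measures on $[1/\kappa,1]$ with total variation at most $B$, let $\hat\nu$ minimize, to within $1/n$, the convex criterion

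$$
J(\nu')=\sup_{z\in\mathcal K}\left|\hat u^\top G(z)\hat v+\frac1z\int\frac{d\nu'(\lambda)}{1+\hat m(z)\lambda}\right|.
$$

El Karoui (2008) used a similar fit to estimate the spectrum of $\Sigma$. Writing $\bar Y_a$ for the mean outcome in group $a$, our estimator is

$$
\hat\tau=\bar Y_1-\bar Y_0-\hat\theta,\qquad \hat\theta=\int\lambda^{-1}\,d\hat\nu(\lambda).
$$

**Theorem 3.2.** *Suppose that $\gamma>1$. For each $\eta>0$ there are $\varepsilon$ and $\mathcal K$ such that*

$$
\sup_P E_P(\hat\tau-\tau)^2\le Cn^{-\omega(\gamma,\kappa)+\eta}.
$$

The next theorem shows that no estimator has a better exponent.

**Theorem 3.3.** *Suppose that $\gamma>1$. For each $\eta>0$,*

$$
\liminf_{n\to\infty}\ \inf_{\tilde\tau}\ \sup_P\ Pr\left(|\tilde\tau-\tau|\ge n^{-\omega(\gamma,\kappa)/2-\eta}\right)\ge\frac12 .
$$

*This remains true if the treatment effect is constant, the errors are Gaussian, and $\Sigma-I$ has rank $O(\log^2n)$.*

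**Corollary 3.4.** *For every $\gamma\in(0,\infty)$ and $\kappa>1$, we have $\mathcal R_n=n^{-\omega(\gamma,\kappa)/2+o(1)}$.*

For known $\Sigma$, the statistic $\hat u^\top\Sigma^{-1}\hat v$ has root-$n$ error for every $\gamma$. The entire loss is therefore due to the unknown covariance. By the last sentence of Theorem 3.3, knowing the limiting spectrum of $\Sigma$ does not remove it.

The proof of Theorem 3.3 compares two mixtures, as in Cai and Low (2011). Its main device is a prior on $\Sigma^{-1}$ that cancels every non-quadratic term of the likelihood, in the spirit of quiet planting (Krzakala and Zdeborová, 2009). The resulting marginal law is a log-concave exponential family whose sufficient statistic is a rational function of a Gram matrix. Choosing that function is a classical condenser problem in rational approximation (Gonchar, 1969). Polyanskiy, Suresh and Wu (2017) used complex-analytic extremal problems in a similar way for population recovery.

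### 3.2 Extension to spillover and explained variance

Lee, Hettinger and Mitra (2023) divide the controls into neighboring and isolated units. Let $f_{\mathrm{nb}}$ and $f_{\mathrm{iso}}$ be the regressions of $Y$ on $X$ in these groups. Under their identification conditions, the effect on the treated when all neighbors are also treated is

$$
\tau_{\mathrm{off}}=E\{Y+f_{\mathrm{nb}}(X)-2f_{\mathrm{iso}}(X)\mid A=1\}.
$$

**Corollary 3.5.** *The minimax root mean squared error is $n^{-\omega(\gamma,\kappa)/2+o(1)}$ in each of the following problems.*

*(a) Estimating $\tau_{\mathrm{off}}$, when both regressions are affine and Assumptions 2.2 and 2.3 hold for all three groups and all pairs of group means.*

*(b) Estimating the explained variance $\beta^\top\Sigma\beta$ from $n$ draws of $X\sim N(0,\Sigma)$ and $Y=X^\top\beta+\epsilon$, where $\epsilon$ is independent centered Gaussian noise, $\mathrm{Var}(Y)\le1$, and $\kappa^{-1}I\preceq\Sigma\preceq I$.*

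Part (b) is the Gaussian-design problem studied by Verzelen and Gassiat (2018) and Kong and Valiant (2018).

## 4 Numerical illustration

Table 1 gives rounded values of the exponent $\omega/2$, evaluated from (3). They are not simulation results.

| | $\gamma\le1$ | $\gamma=2$ | $\gamma=10$ |
|---|---|---|---|
| $\kappa=2$ | 0.50 | 0.39 | 0.28 |
| $\kappa=10$ | 0.50 | 0.22 | 0.13 |

*Table 1: The minimax exponent $\omega(\gamma,\kappa)/2$.*

The loss is large even for moderate values. Take two covariates per unit and $\kappa=10$. Ignoring the $n^{o(1)}$ factor, halving the error requires a study about 23 times as large, compared with four times as large at the root-$n$ rate.

## 5 Discussion

An offset can be carried from one group to another at a polynomial rate even when the covariates outnumber the units. The root-$n$ exponent, however, is lost as soon as $p/n$ exceeds one. A method that attains root-$n$ accuracy in this range must use further structure, such as sparsity or outside information about $\Sigma$.

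Our results have several limitations. We identify the exponent but not the $n^{o(1)}$ factor, and we give no limiting distribution or finite-sample study. The estimator needs bounds on the spectrum of $\Sigma$, and its analysis uses Gaussian covariates with a common covariance. The lower bound carries over to every larger model, including sub-Gaussian covariates with a logistic propensity score. It does not directly cover binary treatment models in which $X$ is required to be marginally Gaussian. Extending the upper bound beyond Gaussian covariates is a natural next step.

---

# Supplementary Materials

## S1 Proofs

### S1.1 A conformal map

Both bounds use the following construction. Fix $\gamma,\kappa>1$, and let $\mathcal E=[e_-,e_+]$ and $\mathcal S=(-\infty,-\ell]$. The Schwarz–Christoffel integral

$$
\zeta(z)=\int_{-\ell}^z\{(x+\ell)(e_--x)(e_+-x)\}^{-1/2}\,dx
$$

maps $\mathbb C_+$ conformally onto a rectangle $(0,I_1)+i(0,I_2)$, where $I_1$ is the denominator in (3). It sends $\mathcal S$, $[-\ell,e_-]$, $\mathcal E$ and $[e_+,\infty)$ to the left, bottom, right and top sides, and $\zeta(\infty)=iI_2$.

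The function $\Phi=\exp(-\pi\zeta/I_2)$ is real on $(-\ell,e_-)$ and on $(e_+,\infty)$. By reflection, it extends holomorphically to $\mathbb C\setminus(\mathcal S\cup\mathcal E)$. Write

$$
|\Phi|=e^{-Lh},\qquad L=\pi I_1/I_2.
$$

Then $h$ is continuous on the Riemann sphere and harmonic off the two slits. It takes values in $[0,1]$, with

$$
h=0\text{ on }\mathcal S\cup\{\infty\},\qquad h=1\text{ on }\mathcal E,\qquad h(0)=\omega(\gamma,\kappa).
$$

Also $\Phi(0)>0$, and $|\Phi(-y+i0)+1|\le Cy^{-1/2}$ for $y\ge\ell$.

### S1.2 Proof of Lemma 3.1

Write $S=\mathbf X^\top\mathbf X/N$, where $\mathbf X$ has $N$ independent $N(0,\Sigma)$ rows $x_i$. Let $\tilde G=(\mathbf X\mathbf X^\top/N-zI)^{-1}$. Then $\hat m=N^{-1}\operatorname{tr}\tilde G$.

On $\mathcal K$, the norms of $G$, $\tilde G$ and $\mathbf XG/\sqrt N=\tilde G\mathbf X/\sqrt N$ are deterministically bounded. Hence $a^\top Gb$ and each $\tilde G_{ii}$ are $CN^{-1/2}$-Lipschitz functions of $\mathbf X$ in Frobenius norm. The Gaussian Poincaré inequality bounds their variances by $C/N$. The same bound holds for the average $\hat m$.

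If $k_1,\dots,k_N\ge0$ are the eigenvalues of $\mathbf X\mathbf X^\top/N$, then Jensen's inequality gives

$$
\operatorname{Im}\bar m\ge E\,\frac1N\sum_i\frac{\operatorname{Im}z}{(k_i+|z|)^2}\ge\frac{\operatorname{Im}z}{(\gamma_N+|z|)^2}.
$$

This proves (i). It also gives $\|(I+\bar m\Sigma)^{-1}\|\le\kappa/\operatorname{Im}\bar m\le C$.

Let $G_1=(S-x_1x_1^\top/N-zI)^{-1}$ and $t_1=(1+x_1^\top G_1x_1/N)^{-1}$. The Sherman–Morrison formula gives

$$
Gx_1=t_1G_1x_1,\qquad G_1-G=t_1G_1x_1x_1^\top G_1/N,\qquad t_1=-z\tilde G_{11}.
$$

Thus $|t_1|\le C$, $Et_1=-z\bar m$ and $\mathrm{Var}(t_1)\le C/N$. For a bounded deterministic vector $y$, exchangeability and the Cauchy–Schwarz inequality yield

$$
\begin{aligned}
E\,a^\top GSy&=E\{t_1(a^\top G_1x_1)(x_1^\top y)\}\\
&=-z\bar m\,E\,a^\top G_1\Sigma y+O(N^{-1/2})\\
&=-z\bar m\,E\,a^\top G\Sigma y+O(N^{-1/2}).
\end{aligned}
$$

Substitute $GS=I+zG$ and $y=(I+\bar m\Sigma)^{-1}b$. We obtain

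$$
a^\top(EG)b=-z^{-1}a^\top(I+\bar m\Sigma)^{-1}b+O(N^{-1/2}).
$$

Together with the variance bound, this proves (ii). Summing over $a=b$ in an orthonormal basis and using the definition of $\hat m$ gives

$$
z\bar m=-1+\gamma_N\int\frac{\bar m\lambda}{1+\bar m\lambda}\,dH(\lambda)+O(N^{-1/2}).
$$

Dividing by $\bar m$ proves (iii). ∎

### S1.3 Proof of Theorem 3.2

Both $\tau$ and $\hat\theta$ are bounded, and a group is too small only with exponentially small probability. We may therefore condition on group labels for which both groups are large enough. Then $\bar Y_1-\bar Y_0$ has mean squared error $O(1/n)$ for the first term of (1), and it remains to bound $\hat\theta-\theta$.

Fix $\gamma'>\gamma/(1-4\varepsilon)$ and a small $\varepsilon_1>0$. Let

$$
\mathcal C=\{w:|w-1|=\sqrt{\gamma'}\},\qquad \mathcal C_1=\{w\in\mathcal C:|\operatorname{Im}w|\ge\varepsilon_1\}.
$$

**Step 1: choice of $\mathcal K$.** Put $\chi(w)=\gamma_N\int\lambda^2|w-\lambda|^{-2}dH(\lambda)$. Direct calculation gives

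$$
\operatorname{Im}Z(w)=\{1-\chi(w)\}\operatorname{Im}w,\qquad
Z(w)-Z(w')=(w-w')\left\{1-\gamma_N\int\frac{\lambda^2\,dH(\lambda)}{(w-\lambda)(w'-\lambda)}\right\}. \tag{S1}
$$

For $w\in\mathcal C$ and $0<\lambda\le1$, we have $|w-\lambda|\ge\sqrt{\gamma'}-(1-\lambda)\ge\sqrt{\gamma'}\lambda$. Hence $\chi(w)\le\gamma_N/\gamma'\le1-c$ for large $n$. So $Z(\mathcal C_1\cap\mathbb C_+)$ lies in a compact set $\mathcal K\subset\mathbb C_+$ that does not depend on $\Sigma$ or $n$. We use this $\mathcal K$.

Take $w\in\mathcal C_1\cap\mathbb C_+$, and put $z=Z(w)$ and $\bar w=-1/\bar m(z)\in\mathbb C_+$. By Lemma 3.1(iii), $\operatorname{Im}Z(\bar w)>0$ for large $n$, so $\chi(\bar w)<1$. The second identity in (S1) and the Cauchy–Schwarz inequality give $|Z(w)-Z(\bar w)|\ge c|w-\bar w|$. Therefore

$$
|w-\bar w|\le CN^{-1/2}. \tag{S2}
$$

**Step 2: the fit is accurate on $\mathcal C_1$.** The statistics $\hat u$, $\hat v$ and $S$ are independent. The first two are unbiased, and their covariance matrices have operator norm at most $C/n$. For $\hat v$ this follows from the fourth-moment bound and the Cauchy–Schwarz inequality. Hence

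$$
E|\hat u^\top G\hat v-u^\top Gv|^2\le C(1/n+p/n^2)\le C/n.
$$

Define

$$
\Xi=\sup_{z\in\mathcal K}\left\{\left|\hat u^\top G\hat v+\frac1z\int\frac{d\nu(\lambda)}{1+\bar m\lambda}\right|+|\hat m-\bar m|\right\}.
$$

The two functions inside the absolute values are holomorphic in $z$. Their squared suprema on $\mathcal K$ are therefore bounded by a constant times their squared $L^2$ norms on a slightly larger compact set. Lemma 3.1 gives $E\Xi^2\le C/n$.

Work on the event that $\Xi$ is below a sufficiently small constant, which fails with probability $O(1/n)$. On this event $\operatorname{Im}\hat m\ge c$ on $\mathcal K$, and $J(\nu)\le C\Xi$. Consequently $J(\hat\nu)\le C\Xi+1/n$. Put

$$
d(w)=\int\frac{d(\hat\nu-\nu)(\lambda)}{\lambda-w},\qquad \hat w(z)=-1/\hat m(z).
$$

Since $-(1+\hat m\lambda)^{-1}=\hat w/(\lambda-\hat w)$, the two bounds on $J$ imply $|d(\hat w(z))|\le C(\Xi+1/n)$ on $\mathcal K$. Also $|\hat w-\bar w|\le C\Xi$, and $d$ is Lipschitz on $\{\operatorname{Im}w\ge c\}$. By (S2) and the symmetry of $d$ under conjugation,

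$$
\rho:=\sup_{\mathcal C_1}|d|\le C(\Xi+n^{-1/2}). \tag{S3}
$$

**Step 3: extrapolation.** The Joukowski map

$$
z_0(w)=1+\gamma'+(w-1)+\frac{\gamma'}{w-1}
$$

sends the disc bounded by $\mathcal C$ conformally onto the Riemann sphere minus the slit $\mathcal E$ for $\gamma'$. It sends $0$ to $0$ and $[1/\kappa,1]$ onto $[-\infty,-\ell(\gamma',\kappa)]$.

Take $h$ from Section S1.1 with parameters $(\gamma',\kappa)$, and put $h_0=h\circ z_0$. This function is harmonic on the disc minus $[1/\kappa,1]$. It equals $1$ on $\mathcal C$, $0$ on $[1/\kappa,1]$, and $\omega(\gamma',\kappa)$ at the origin. Let $h_1$ be the harmonic measure of $\mathcal C\setminus\mathcal C_1$ in the disc.

Let $\mathcal D$ be the part of the disc where $h_0>\varepsilon_1$. It contains the origin and has positive distance from $[1/\kappa,1]$. Thus $|d|\le C_1$ on its closure, for a deterministic constant $C_1$. If $\rho>0$, the maximum principle for the subharmonic function $\log|d|$ gives

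$$
\log\frac{|d|}{C_1}\le\left(\frac{h_0-\varepsilon_1}{1-\varepsilon_1}-h_1\right)\log\frac{\rho}{C_1}\quad\text{on }\mathcal D.
$$

Indeed, the bracket equals $1$ on $\mathcal C_1$ and is nonpositive on the rest of the boundary. The four endpoints of $\mathcal C_1$ may be ignored because the difference of the two sides is bounded above. If $\rho=0$, then $d\equiv0$.

Since $d(0)=\hat\theta-\theta$, we conclude that

$$
|\hat\theta-\theta|\le C\rho^{\omega_1},\qquad \omega_1=\frac{\omega(\gamma',\kappa)-\varepsilon_1}{1-\varepsilon_1}-h_1(0).
$$

As $\varepsilon_1\to0$, we have $h_1(0)\to0$. By continuity of $\omega$, we can choose $\varepsilon$, $\gamma'$ and $\varepsilon_1$ so that $\max\{0,\omega(\gamma,\kappa)-\eta\}<\omega_1<1$. Then (S3) and Jensen's inequality give $E(\hat\theta-\theta)^2\le Cn^{-\omega_1}$. ∎

### S1.4 Two lemmas for the lower bound

The first lemma provides a rational function that vanishes at zero and is almost constant on $\mathcal E$.

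**Lemma S1.** *Let $\gamma,\kappa'>1$ and $\omega(\gamma,\kappa')<\omega_2<1$. There is a compact interval $\mathcal E^+\subset(0,\infty)$, containing $\mathcal E$ in its interior, with the following property. For all large $N$ there are $R=O(\log^2N)$, numbers $\ell_j\ge\ell(\gamma,\kappa')$, real numbers $\delta_j$, and $c_N\ge N^{-\omega_2/2}$ such that*

$$
F(x)=\sum_{j=1}^R\delta_j\frac{x}{x+\ell_j}
$$

*satisfies*

$$
\|\delta\|_1=o(1),\qquad \sup_{\mathcal E^+}\big(|F-c_N|+|F'|\big)=o(N^{-1/2}).
$$

*Proof.* Use Section S1.1 with parameters $(\gamma,\kappa')$, and write $\ell'=\ell(\gamma,\kappa')$ and $\omega'=\omega(\gamma,\kappa')$. Apply Cauchy's formula to the bounded function $\Phi^k$ on the slit plane, with kernel $(x-z)^{-1}-x^{-1}$. This gives

$$
\Phi^k(z)-\Phi^k(0)=F_k(z)+\frac1\pi\int_{\mathcal E}\frac{z\operatorname{Im}\Phi^k(x+i0)}{x(x-z)}\,dx,
$$

where

$$
F_k(z)=\int_{\ell'}^\infty\frac z{z+y}\,d\varrho_k(y),\qquad d\varrho_k(y)=\frac{\operatorname{Im}\Phi^k(-y+i0)}{\pi y}\,dy.
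$$

On $\mathcal S$ we have $|\Phi|=1$, so $|\operatorname{Im}\Phi^k|\le k|\operatorname{Im}\Phi|\le Cky^{-1/2}$. Thus $\varrho_k$ has total variation at most $Ck$.

Choose $\varepsilon_2>0$ with $\omega'/(1-\varepsilon_2)<\omega_2$. Take a thin ellipse around $\mathcal E$, with $\mathcal S$ outside it, on which $h\ge1-\varepsilon_2$. On this ellipse, both $\Phi^k$ and the integral over $\mathcal E$ are $O(e^{-Lk(1-\varepsilon_2)})$. The function $F_k$ is holomorphic inside the ellipse. Cauchy's estimates therefore give

$$
|F_k+\Phi^k(0)|+|F_k'|\le Ce^{-Lk(1-\varepsilon_2)}
$$

on a fixed interval $\mathcal E^+$ inside the ellipse, which we may take to be as in the statement.

Put $k=\lceil\log N/\{2L(1-\varepsilon_2)\}\rceil$ and $c_N=\Phi^k(0)/\log^2N=e^{-Lk\omega'}/\log^2N$. Then $-F_k/\log^2N$ has all the required properties, except that its representing measure is not discrete.

To discretize it, put $s=1/y\in[0,1/\ell']$. The integrand and its $x$-derivative become $xs/(1+xs)$ and $s/(1+xs)^2$. Uniformly in $x\in\mathcal E^+$, these are bounded and holomorphic in $s$ on a fixed neighborhood of $[0,1/\ell']$. By Bernstein's theorem they are within $Ce^{-cr}$ of polynomials in $s$ of degree $r$.

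Take $r=\lceil\log^2N\rceil$. By Carathéodory's theorem, the positive and negative parts of the measure can each be replaced by a positive measure on $[0,1/\ell']$ with at most $r+2$ atoms and the same moments of orders $0,\dots,r$. This does not increase the total variation, and it changes the function and its derivative on $\mathcal E^+$ by $O(e^{-c\log^2N})$. Atoms at $s=0$ contribute nothing and are discarded. ∎

The second lemma is a variance bound. We write $f[x,y]$ for the divided difference of $f$, with $f[x,x]=f'(x)$.

**Lemma S2.** *Let $U$ be a random $k\times k$ positive definite matrix with density proportional to*

$$
(\det U)^{(p-k-1)/2}\,e^{-\operatorname{tr}(\Lambda U)}\prod_{j=1}^r\det(U+\ell_jI)^{-1/2}\exp\left[\operatorname{tr}\{\Theta_jU(U+\ell_jI)^{-1}\}\right].
$$

*Here $\Lambda\succ0$, $\ell_j>0$, $\Theta_j\succeq0$, and $d_0:=p-k-r-1>0$. Then the negative log-density has second derivative at least $(d_0/2)\operatorname{tr}\{(U^{-1}\Delta)^2\}$ in each symmetric direction $\Delta$. Moreover, for a smooth bounded function $f$ and real vectors $x,y$,*

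$$
\mathrm{Var}\{x^\top f(U)y\}\le\frac{2|x|^2|y|^2}{d_0}\,E\max_{i,l}\ k_ik_l\,f[k_i,k_l]^2,
$$

*where the $k_i$ are the eigenvalues of $U$.*

*Proof.* In an eigenbasis of $U$, the second derivative of $-\log\det(U+\ell I)$ is

$$
\sum_{i,l}\frac{\Delta_{il}^2}{(k_i+\ell)(k_l+\ell)},
$$

which is largest at $\ell=0$. Also $U(U+\ell I)^{-1}=I-\ell(U+\ell I)^{-1}$ is operator concave. These two facts prove the first claim.

The Brascamp–Lieb inequality states that if $V$ is $C^2$ with positive definite Hessian on an open convex set, then $\mathrm{Var}(\psi)\le E\langle(\nabla^2V)^{-1}\nabla\psi,\nabla\psi\rangle$ under the probability density proportional to $e^{-V}$ (Brascamp and Lieb, 1976; Bobkov and Ledoux, 2000). The derivative of $x^\top f(U)y$ in the direction $\Delta$ is $\sum_{i,l}x_if[k_i,k_l]\Delta_{il}y_l$. By the Cauchy–Schwarz inequality, its square is at most

$$
|x|^2|y|^2\,\max_{i,l}k_ik_lf[k_i,k_l]^2\ \operatorname{tr}\{(U^{-1}\Delta)^2\}.
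$$

The second claim follows. ∎

For $f(x)=x/(x+\ell)$ and all $x,y>0$, we will use the bound

$$
\sqrt{xy}\,|f[x,y]|=\frac{\ell\sqrt{xy}}{(x+\ell)(y+\ell)}\le\frac14. \tag{S4}
$$

### S1.5 Proof of Theorem 3.3

In this proof $N=n+2$. Choose $\kappa'\in(1,\kappa)$ and $\omega_2$ with

$$
\omega(\gamma,\kappa')<\omega_2<\min\{1,\ \omega(\gamma,\kappa)+\eta\}.
$$

Take $F$, $\delta_j$, $\ell_j$ and $c_N$ from Lemma S1. Define $a,b\in\mathbb R^R$ by $a_j=|\delta_j|^{1/2}$ and $b_j=\operatorname{sign}(\delta_j)|\delta_j|^{1/2}$. Then $|a|^2=|b|^2=\|\delta\|_1=o(1)$. Put $\Lambda=\operatorname{diag}(\ell_j)$ and $d_0=p-N-R-1$. Since $\gamma>1$, we have $d_0\ge cN$ for large $n$.

**Step 1: an auxiliary experiment and a conjugate prior.** For $\Gamma\in\mathbb R^{p\times R}$, write

$$
\Omega=I+\Gamma\Gamma^\top,\qquad \Psi=\Omega^{-1},\qquad Q=\Gamma^\top\Gamma,\qquad W=\Gamma^\top\Psi\Gamma=Q(I+Q)^{-1}.
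$$

For a fixed $M\in\mathbb R^{N\times R}$, let $D\in\mathbb R^{N\times p}$ have mean $M\Gamma^\top\Psi$ and independent Gaussian rows with covariance $\Psi$. If $\varphi$ is the standard Gaussian density, the density of $D$ is

$$
\varphi(D)\det(I+Q)^{N/2}\exp\left\{-\tfrac12\|D\Gamma\|_F^2+\operatorname{tr}(D\Gamma M^\top)-\tfrac12\operatorname{tr}(MWM^\top)\right\}.
$$

Give $\Gamma$ the prior density proportional to

$$
\det(I+Q)^{-N/2}\exp\left\{-\tfrac N2\operatorname{tr}(\Lambda Q)+\tfrac12\operatorname{tr}(MWM^\top)\right\}. \tag{S5}
$$

This is integrable because $0\preceq W\preceq I$. In the product of the last two displays, the determinants and the terms in $W$ cancel. What remains is Gaussian in each column of $\Gamma$.

Let $K=DD^\top/N$ and $G^j=K(K+\ell_jI)^{-1}$, and let $M_j$ be the $j$th column of $M$. Integrating the product over $\Gamma$ gives, up to a factor that does not depend on $D$ or $M$,

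$$
\varphi(D)\prod_{j=1}^R\det(K+\ell_jI)^{-1/2}\exp\left(\tfrac12M_j^\top G^jM_j\right). \tag{S6}
$$

Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors of $\mathbb R^N$. Our two hypotheses are

$$
M_\pm=\sqrt N\,(\mathbf e_1a^\top\pm\mathbf e_2b^\top).
$$

They give the same prior (S5) for $\Gamma$. The first two rows of $D$ have means $\sqrt N\,u$ and $\sqrt N\,\tilde v$, where $u=\Psi\Gamma a$ and $\tilde v=\pm\Psi\Gamma b$. The other rows have mean zero. Define

$$
\vartheta=u^\top\Omega\tilde v=\pm a^\top Wb.
$$

**Step 2: the two marginal laws are close.** Let $P_\circ$ be the law (S6) with $M=0$, and put $T=N\,F(K)_{12}$. For $t\in[-1,1]$, define $P_t$ by

$$
\frac{dP_t}{dP_\circ}\propto\exp\left\{\frac N2\sum_j|\delta_j|(G^j_{11}+G^j_{22})+tT\right\}.
$$

Then $P_{\pm1}$ is the marginal law of $D$ under $M_\pm$. The exponent equals $\sum_j\operatorname{tr}(\Theta_jG^j)$, where $\Theta_j$ is zero outside its leading block

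$$
\frac N2\begin{pmatrix}|\delta_j|&t\delta_j\\ t\delta_j&|\delta_j|\end{pmatrix}\succeq0.
$$

In particular, the exponent lies in $[0,N\|\delta\|_1]$, so $dP_t/dP_\circ\le e^{o(N)}$.

Under $P_\circ$ we can write $D=\mathbf Z\Psi^{1/2}$, where $\mathbf Z$ is standard Gaussian and independent of $\Gamma$. Let $\Pi$ project onto the orthogonal complement of the columns of $\Gamma$. Then $\Pi\preceq\Psi\preceq I$, so

$$
\mathbf Z\Pi\mathbf Z^\top/N\preceq K\preceq\mathbf Z\mathbf Z^\top/N.
$$

For $q\ge N$, the singular values of an $N\times q$ standard Gaussian matrix lie within $\sqrt N+s$ of $\sqrt q$ with probability at least $1-2e^{-s^2/2}$ (Davidson and Szarek, 2001). Apply this with $q=p$ and $q=p-R$. The spectrum of $K$ lies in $\mathcal E^+$ except with $P_\circ$-probability $Ce^{-cN}$. By the density bound, the same holds under every $P_t$, with a smaller $c$.

By the Wishart density formula, the law of $K$ under $P_t$ has the form in Lemma S2 with $k=N$ and $r=R$. We bound the divided differences of $F$ by Lemma S1 when the spectrum lies in $\mathcal E^+$, and by (S4) otherwise. Uniformly in $t$ and $j$, this gives

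$$
\mathrm{Var}_t(T)\le CN\left\{\sup_{\mathcal E^+}|F'|^2+e^{-cN}\right\}=o(1),\qquad \mathrm{Var}_t(G^j_{12})\le C/N. \tag{S7}
$$

Since $(P_t)$ is an exponential family with sufficient statistic $T$,

$$
\mathrm{KL}(P_1\|P_{-1})+\mathrm{KL}(P_{-1}\|P_1)=2\int_{-1}^1\mathrm{Var}_t(T)\,dt=o(1).
$$

By Pinsker's inequality, the total variation distance between $P_1$ and $P_{-1}$ tends to zero.

**Step 3: the two targets are separated.** By Fubini's theorem, the integral of (S5) over $\Gamma$ equals the integral of (S6) over $D$, up to a factor that does not depend on $M$. Substitute

$$
M=\{I+s(\mathbf e_1\mathbf e_2^\top+\mathbf e_2\mathbf e_1^\top)\}M_+
$$

and differentiate the logarithms of both integrals at $s=0$. This is permitted because $W$ and the $G^j$ are bounded. After division by $N$, we obtain

$$
2E(a^\top Wb)=E_1\{F(K)_{11}+F(K)_{22}\}+2\sum_j|\delta_j|\,E_1G^j_{12}.
$$

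By Lemma S1 and the spectral bound in Step 2, the first term on the right is $2c_N+o(N^{-1/2})$.

The law $P_0$ is invariant under a change of sign of the second row of $D$, so $E_0G^j_{12}=0$. By (S7),

$$
|E_1G^j_{12}|\le\int_0^1|\mathrm{Cov}_t(G^j_{12},T)|\,dt=o(N^{-1/2}).
$$

Hence $E(a^\top Wb)=c_N+o(N^{-1/2})$.

Under (S5), the matrix $Q$ has density proportional to

$$
(\det Q)^{(p-R-1)/2}\det(I+Q)^{-N/2}\exp\left[-\tfrac N2\operatorname{tr}(\Lambda Q)+\tfrac N2\operatorname{tr}\{(aa^\top+bb^\top)W\}\right]. \tag{S8}
$$

This has the form in Lemma S2 with $k=R$, $r=N$ and all shifts equal to one. By (S4), $\mathrm{Var}(a^\top Wb)=o(1/N)$. Since $c_N\sqrt N\to\infty$, Chebyshev's inequality shows that

$$
a^\top Wb\ge c_N/2\quad\text{with prior probability }1-o(1). \tag{S9}
$$

**Step 4: the spectral constraint.** We show that $\|Q\|\le\kappa-1$ with prior probability $1-o(1)$. The last term in the exponent of (S8) lies in $[0,N\|\delta\|_1]$. It therefore suffices to prove a failure probability of at most $e^{-cN}$ with that term removed.

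Let $V$ be the resulting negative log-density, which is convex by Lemma S2. It is minimized at $Q_0=\operatorname{diag}(r_j)$, where

$$
\frac{(p-R-1)/N}{r_j}-\frac1{1+r_j}=\ell_j.
$$

The left side is decreasing in $r_j$, and $\ell_j\ge\gamma/(\kappa'-1)-1/\kappa'$. Hence $\|Q_0\|\le\kappa'-1+o(1)$.

If $\|Q\|>\kappa-1$, the segment from $Q_0$ to $Q$ has an initial part of Frobenius length at least $(\kappa-\kappa')/2$ on which the operator norm is at most $\kappa-1$. On that part, Lemma S2 bounds the second derivative of $V$ below by $d_0\|\Delta\|_F^2/(2\kappa^2)$. Thus $V(Q)-V(Q_0)\ge cN$.

Convexity gives $V\{(Q+Q_0)/2\}\le\{V(Q)+V(Q_0)\}/2$. A change of variables then yields

$$
E\exp[\{V(Q)-V(Q_0)\}/2]\le2^{R(R+1)/2}.
$$

By Markov's inequality the failure probability is at most $2^{R^2}e^{-cN/2}$. This suffices, since $R=O(\log^2N)$.

**Step 5: embedding in the policy model.** Given $(\Psi,u,\tilde v)$, consider the law

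$$
A\sim\mathrm{Bernoulli}(1/2),\qquad Y\sim N(0,1)\text{ independent of }A,\qquad X\mid A,Y\sim N\big((A-\tfrac12)u+\tfrac12Y\tilde v,\ \Psi\big).
$$

Within each group, $(X,Y)$ is Gaussian. We have $\mu_1-\mu_0=u$ and $\Sigma=\Psi+\tilde v\tilde v^\top/4$. The regression slope is the same in both groups,

$$
\beta=\frac{\Omega\tilde v}{2+q/2},\qquad q=\tilde v^\top\Omega\tilde v\le|b|^2\le1.
$$

Thus Assumption 2.1 holds with a constant treatment effect. The unadjusted DiD is zero, so (1) gives

$$
\tau=-\frac{\vartheta}{2+q/2}. \tag{S10}
$$

For any $y$ with $|y|\le1$, the identity $\Psi\Gamma=\Gamma(I+Q)^{-1}$ gives

$$
(\Psi\Gamma y)(\Psi\Gamma y)^\top\preceq\Gamma(I+Q)^{-1}\Gamma^\top=I-\Psi. \tag{S11}
$$

Hence $\Sigma\preceq I$, and $\Sigma-I$ has rank at most $R$. On the event in Step 4, $\Sigma\succeq\Psi\succeq\kappa^{-1}I$. Finally, $u^\top\Sigma^{-1}u\le a^\top Wa\le1$ and $EY^4=3\le B^2$. So the law satisfies Assumptions 2.1–2.3 with prior probability $1-o(1)$.

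A sample from this law can be generated from $D$ without knowing the parameters. Draw the $n$ pairs $(A_i,Y_i)$. Let $O_1$ be the $n\times2$ matrix with rows $(A_i-\tfrac12,\ Y_i/2)/\sqrt N$. Then $\|O_1\|\le1$ with probability $1-o(1)$. On that event, the $n\times N$ matrix

$$
O=\big[\,O_1,\ (I-O_1O_1^\top)^{1/2}\,\big]
$$

has orthonormal rows. The rows of $OD$ are therefore independent, with exactly the required conditional law of the $X_i$.

It follows from Step 2 that the two mixtures of the observed sample are within $o(1)$ in total variation. By (S9) and (S10), with probability $1-o(1)$ we have $\tau\le-c_N/6$ under $M_+$ and $\tau\ge c_N/6$ under $M_-$. The sign of any estimator $\tilde\tau$ defines a test between the mixtures, and its two error probabilities sum to at least $1-o(1)$. Therefore

$$
\sup_P Pr(|\tilde\tau-\tau|\ge c_N/6)\ge\tfrac12-o(1),
$$

uniformly over estimators. For large $n$, $c_N/6\ge n^{-\omega(\gamma,\kappa)/2-\eta}$. ∎

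### S1.6 Proof of Corollary 3.4

For $\gamma>1$, combine Theorems 3.2 and 3.3.

For $\gamma\le1$, append independent $N(0,1)$ coordinates to $X$ so that the dimension ratio tends to some $\gamma'>1$. This preserves the assumptions and the value of $\tau$. Apply Theorem 3.2 and let $\gamma'\downarrow1$ to obtain $\mathcal R_n\le n^{-1/2+o(1)}$. The bound $\mathcal R_n\ge cn^{-1/2}$ follows by comparing two laws that differ only by a shift of order $n^{-1/2}$ in a Gaussian treated outcome. ∎

### S1.7 Proof of Corollary 3.5

The proof of Theorem 3.2 estimates any form $u^\top\Sigma^{-1}v$ with $|u||v|\le B$. It uses only two independent unbiased estimators of $u$ and $v$ with covariance $O(1/n)$ in operator norm, and an independent sample covariance whose degrees of freedom are an arbitrarily large fraction of $n$.

In (a), $\tau_{\mathrm{off}}$ is a linear combination of three group means and two such forms, one for each control group. In (b), the target is $v^\top\Sigma^{-1}v$ with $v=E(XY)$, and we estimate $v$ twice from disjoint subsamples. This proves both upper bounds for $\gamma>1$.

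For the lower bound in (a), use the law in Step 5 of Section S1.5 and label each control as neighboring or isolated by a fair coin. The two control regressions coincide, so $\tau_{\mathrm{off}}=\tau$.

For the lower bound in (b), put $u_\pm=(u\pm\tilde v)/4$ and consider the two regression laws

$$
Y\sim N(0,1),\qquad X\mid Y\sim N(Yu_\pm,\Psi).
$$

By (S11) and Step 4, both lie in the model with prior probability $1-o(1)$. A sample from either can be generated from $D$ as in Step 5, taking the rows of $O_1$ to be $Y_i(1,\pm1)/(4\sqrt N)$.

The two explained variances are $q_\pm/(1+q_\pm)$, where $q_\pm=u_\pm^\top\Omega u_\pm\le1/4$. Moreover, $\vartheta=4(q_+-q_-)$. An estimator with worst-case root mean squared error $o(c_N)$ along a subsequence would therefore determine the sign of $\vartheta$ from $D$ with probability tending to one, by (S9). This contradicts Step 2.

For $\gamma\le1$, the upper bounds follow by appending coordinates as in Section S1.6. The lower bounds follow from regular one-parameter Gaussian submodels. ∎
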